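\documentclass[10pt]{amsart}
\usepackage{amsfonts, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{mainA}{Theorem \ref{THM:Mg}}
\newtheorem*{mainB}{Theorem \ref{THM:secondary}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\FZ}{\mathrm{FZ}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\ph}{\varphi}

\title[String Operations Beyond the Stable Range]{The Homology of the Space of String Operations Beyond the Stable Range}
\author{Claude}
\date{Autonomous unpublished manuscript}

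\begin{document}
\begin{abstract}
The operations on the Hochschild complex of an algebra with a homotopy co-inner product are parametrized by moduli spaces of Riemann surfaces. We compute the rational homology of these spaces, for surfaces of genus $g$ with at most one boundary circle, in all degrees up to $\frac45g-1$. The Madsen--Weiss theorem covers the degrees up to $\frac23g$. We show that the cohomology is tautological throughout the larger range, and that the Faber--Zagier relations are a basis for its relations. We also determine the rational limit in the secondary stability theorem of Galatius, Kupers and Randal-Williams.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\M_g$ be the moduli space of Riemann surfaces of genus $g$. By Harer's stability theorem \cite{H}, in the sharp form of \cite{B,R2,GKR1}, its cohomology is independent of $g$ in degrees up to about $\frac23g$. Madsen and Weiss \cite{MW} proved Mumford's conjecture that the rational cohomology in this range is a polynomial ring $\Q[\kappa_1,\kappa_2,\dots]$, with $\kappa_j$ of degree $2j$.

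Our reason for looking past this range comes from string topology. Poirier and Tradler \cite{PT} showed that directed planar trees index the cells of a ball. This was a first step toward identifying the space of directed graphs which acts, by \cite{TZ}, on the Hochschild complex of a $V_\infty$ algebra. Kontsevich, Takeda and Vlassopoulos \cite{KTV} have since shown that these graphs compute the homology of moduli spaces. It remains to say what this homology is. The stable classes act trivially in string topology \cite{Ta}, and, as is pointed out in \cite{DPR}, little is known about the others.

In this paper we compute the rational homology up to degree $\frac45g-1$. To state the result, let
\[
\sA=\sum_{j\ge0}\frac{(6j)!}{(3j)!(2j)!}\,t^j,\qquad
\sB=\sum_{j\ge0}\frac{(6j)!}{(3j)!(2j)!}\,\frac{6j+1}{6j-1}\,t^j .
\]
Take a variable $p_w$ of weight $w$ for each positive integer $w\not\equiv2\pmod 3$, and put
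\[
X=1+p_3t+p_6t^2+\cdots,\qquad Y=p_1+p_4t+p_7t^2+\cdots,\qquad \Psi=X\sA+Y\sB .
\]
Let $\gamma$ be obtained from $\log\Psi$ by replacing $t^j$ with $\kappa_jt^j$, where $\kappa_0=2g-2$. For a partition $\tau$ with no part congruent to $2$ modulo $3$, let $\FZ_{k,\tau}$ be the coefficient of $t^kp^\tau$ in $e^{-\gamma}$. Faber and Zagier conjectured, and Pandharipande and Pixton \cite{PP} proved, that $\FZ_{k,\tau}$ vanishes on $\M_g$ when $3k-g-1-|\tau|$ is even and non-negative.

\begin{mainA}
Let $5d\le 4g-5$. Then $H^d(\M_g;\Q)$ is spanned by monomials in the classes $\kappa_j$. In particular it is zero if $d$ is odd. If $d=2k$, the polynomials $\FZ_{k,\tau}$ with $3k-g-1-|\tau|$ even and non-negative are a basis for the relations among these monomials.
\end{mainA}

The completeness of the Faber--Zagier relations is a well-known conjecture; see \cite{F,PP,PPZ}. To our knowledge, neither completeness nor the vanishing of odd cohomology was known in any range of slope greater than $\frac23$.

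The closest earlier work is that of Galatius, Kupers and Randal-Williams \cite{GKR1}. Write $\Gamma_{g,b}$ for the mapping class group of the surface $\Sigma_{g,b}$ with $b$ boundary circles. They proved that $H_d(\Gamma_{g,1},\Gamma_{g-1,1};\Q)$ is periodic below slope $\frac45$, under multiplication by a class $\ph\in H_2(\Gamma_{3,1};\Q)$. Their theorem does not give the values of these groups. We compute them in Section \ref{SEC:Secondary}. In the statement, $R=\bigoplus_gC_*(B\Gamma_{g,1};\Q)$, and $\sigma$ is the map which adds a handle.

\begin{mainB}
The map $\sigma$ is injective on $H(R)[\ph^{-1}]$, and
\[
H(R/\sigma)[\ph^{-1}]\cong\Q[\ph^{\pm1},b_1,b_3,b_4,b_6,b_7,\dots],
\]
with one generator $b_w$ of genus $2w$ and degree $2w$ for each positive $w\not\equiv2\pmod3$.
\end{mainB}

The idea of the proof is as follows. The class $\ph^N$ is obtained by letting $2N$ small handles travel around a homology basis of a surface of genus $N$. Suppose that we could ignore collisions and rotations of the handles. Then, for any class $z$ of genus $g$, the product $z\ph^N$ would come from the homology of $\Gamma_{g+N,1}$ with coefficients in $\Lambda^{2N}H_1\cong\Lambda^{2g}H_1$. For large $N$ this twisted homology is stable, and so it is known. An induction shows that collisions and rotations can indeed be ignored.

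The argument uses the composition of string operations and does not depend on a particular cell structure. The integrals in Section \ref{SEC:Free} are modeled on topological Landau--Ginzburg theory \cite{V}, and we compute with them by the contraction method of Kawazumi and Morita \cite{KM}. The link between the Faber--Zagier relations and a cubic potential is due to \cite{PPZ}; see also \cite{J}.

\section{Preliminaries on the Surface Operad}\label{SEC:Operad}

In this section we recall the results we need, and construct truncations of $R$ on which all surfaces still act.

All chain complexes are rational. Besides the homological degree $d$ they carry a $\Z$-grading $g$, called the genus. The \emph{excess} of the bidegree $(g,d)$ is $\delta=3d-2g$. We write $H(E)_\delta$ for the homology of $E$ in excess $\delta$.

\begin{defn}
Let $\cS_g(n)\simeq C_*(B\Gamma_{g,n+1})$ be the chains on the moduli space of surfaces of genus $g$ with $n$ incoming boundary circles and one outgoing boundary circle. Gluing makes $\cS=\bigoplus_g\cS_g$ a dg operad \cite{Ti}. Its genus zero part $\cD$ is equivalent to the framed little disks operad. A \emph{surface algebra} is an algebra over $\cS$. The initial surface algebra is $R=\cS(0)$.
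\end{defn}

A surface algebra $E$ is a unital $E_2$-algebra, so $H(E)$ is a graded commutative algebra over $H(R)$. Let $\sigma\in H_{1,0}(R)$ be the class of a point. It has excess $-2$. The cone $E/\sigma$ of left multiplication by $\sigma$ is a right $E$-module, and there is an exact sequence
\begin{equation}\label{EQN:les}
H(E)_{\delta+2}\xrightarrow{\ \sigma\ }H(E)_\delta\to H(E/\sigma)_\delta\to H(E)_{\delta-1}\xrightarrow{\ \sigma\ }H(E)_{\delta-3}.
\end{equation}

\begin{thm}\label{THM:known}
The following are known.
\begin{enumerate}
\item\label{K:boundary} The map $H_d(\Gamma_{g,1})\to H_d(\Gamma_{g,b})$, $b\geq 1$, is an isomorphism for $3d\le2g$ \cite{B,R2}.
\item\label{K:Harer} $H(R/\sigma)$ vanishes in negative excess \cite{GKR1}.
\item\label{K:MW} The stable cohomology of $\Gamma_{g,1}$ is $\Q[\kappa_1,\kappa_2,\dots]$ \cite{MW}.
\item\label{K:low} We have $H_1(\Gamma_{2,b})=0$ and $H_2(\Gamma_{2,0})=0$. The group $H_2(\Gamma_{3,1})$ is spanned by a class $\ph$ on which $\kappa_1$ is non-zero; see \cite{GKR1,Mu}.
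\item\label{K:GKR} $H_{g,d}(R/(\sigma,\ph))=0$ for $5d<4g$. This is the rational form of \cite[Theorem A]{GKR1}.
\end{enumerate}
\end{thm}

The class $\ph$ has excess $0$. Gluing $\sigma$ and $\ph$ into a pair of pants gives cycles in $\cS(1)$, which we denote by the same letters. Let $\sigma$ act on $\cS(k)$ at the output. Parts \eqref{K:boundary}, \eqref{K:Harer} and \eqref{K:MW} imply that, for all $k$,
\begin{equation}\label{EQN:Sk}
H(\cS(k)/\sigma)_\delta=0\ \text{ for }\delta<0,\qquad H(\cS(k))[\sigma^{-1}]\text{ lies in even degrees}.
\end{equation}

We will twice need to recognize $\ph$. The Hodge class $\lambda=\kappa_1/12$ is pulled back from $\Sp_{2g}(\Z)$. Let $T$ lie in the kernel of $\Gamma_{2,b}\to\Sp_4(\Z)$. By \eqref{K:low}, the loop $T$ bounds a $2$-chain, and this chain maps to a cycle in $B\Sp_4(\Z)$. Let $\mu(T)$ be the value of $\lambda$ on that cycle. It is additive in $T$, and by \eqref{K:low} it depends only on the image of $T$ in $\Gamma_{2,0}$. Up to a factor it is Meyer's function. Mumford's relation $10\lambda=\delta_0+2\delta_1$ on $\overline{\M}_2$ \cite{Mu} gives
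\begin{equation}\label{EQN:Meyer}
\mu(T)=\pm\tfrac15\quad\text{for the Dehn twist $T$ about a curve separating the two handles.}
\end{equation}

\begin{lem}\label{LEM:Massey}
Let $E$ be a surface algebra and $v\in H(E)$. If $\sigma v=0$, then $\ph v\in\sigma H(E)$.
\end{lem}
\begin{proof}
Let $x\in\cS_1(1)$ be the $1$-cycle given by the twist about the outgoing boundary. Choose $2$-chains $a,b\in\cS_2(1)$ with $\partial a=\sigma x$ and $\partial b=x\sigma$. Then $a\sigma-\sigma b$ is a cycle in $\cS_3(1)$, on which $\lambda$ takes the value $\mu(\sigma x)-\mu(x\sigma)$. Here $\sigma x$ is a twist as in \eqref{EQN:Meyer} and $x\sigma$ is a boundary twist, so the value is $\pm\frac15$. By Theorem \ref{THM:known}\eqref{K:boundary} and \eqref{K:low}, the cycle represents a non-zero multiple of $\ph$.

Represent $v$ by a cycle and write $\sigma v=\partial w$. Then $xw+bv$ is a cycle, and
\[
(a\sigma-\sigma b)v=\partial(aw)-\sigma(xw+bv).\qedhere
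\]
\end{proof}

Write $\ph_0$ for the action of $\ph$ on $\cS(k)$ at the output, and $\ph_i$ for its action at the $i$th input. These operators commute.

\begin{lem}\label{LEM:nilpotent}
Every class in $H(\cS(k))$ is killed by a power of $\ph_0-\ph_i$.
\end{lem}
\begin{proof}
Fix $g$ and $d$, and let $N_r=H_d(\cS_g(k+r))_{S_r}$. This is the homology of a bundle over $B\Gamma_{g,k+1}$ whose fiber is the space of $r$ unordered framed points in $\Sigma_{g,k+1}$. Let $s_0,s_i:N_r\to N_{r+1}$ add a point near the output, respectively near the $i$th input. Inserting $\ph$ at all $r$ points gives maps $N_r\to H(\cS(k))$ which carry $s_0$ and $s_i$ to $\ph_0$ and $\ph_i$.

Let $t:N_r\to N_{r-1}$ be the sum over all ways of forgetting a point. Then $[t,s_0]=[t,s_i]=1$. Hence $t$ commutes with $s_0-s_i$, and so kills $(s_0-s_i)^rz$ for all $z\in N_0$. Over $\Q$, the relation $[t,s_0]=1$ also implies that the kernel of $t$ meets the image of $s_0$ only in zero. By homological stability for configuration spaces with labels \cite{R1} and the Serre spectral sequence, $s_0$ maps onto $N_r$ for large $r$. Thus $(s_0-s_i)^rz=0$ for large $r$.
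\end{proof}

\begin{lem}\label{LEM:truncation}
For each $n\ge0$ there is a surface algebra $E$ such that
\begin{enumerate}
\item $\ph$ is invertible in $H(E)$,
\item $H(E)_\delta=0$ for $\delta>n$, and
\item $H(R/\sigma)[\ph^{-1}]\to H(E/\sigma)$ is an isomorphism in excess at most $n$.
\end{enumerate}
\end{lem}
\begin{proof}
Starting from $R$, we adjoin free generators of two kinds. For each cycle of excess greater than $n$, we adjoin a single generator which bounds it. This generator has excess at least $n+4$. For each pair $(a,b)$ with $\partial a=0$ and $\partial b=\ph a$, we adjoin a pair of generators $e,e'$ with $\partial e=a$ and $\partial e'=\ph e-b$. Let $E$ be the result of repeating this countably many times. The single generators ensure (2). The pairs make the fiber of $\ph:E\to E$ acyclic, which is (1).

We now filter $E$ by giving positive weights to the generators. A single generator gets a weight greater than that of its boundary. The generators $e,e'$ get a common weight greater than those of $a$ and $b$. In the associated graded algebra, the only remaining differentials on generators are $\partial e'=\ph e$. That algebra is therefore a sum of complexes indexed by the finite multisets of single generators and pairs. A multiset with $k$ elements contributes a retract of a shift of $\cS(k)$, with the cone of $\ph_i$ taken at each input $i$ which carries a pair.

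Now invert $\ph_0$. By Lemma \ref{LEM:nilpotent}, every summand which involves a pair becomes acyclic. The empty multiset gives $R[\ph^{-1}]$. By \eqref{EQN:Sk}, the homology modulo $\sigma$ of every other summand lies in excess at least $n+4$. The same then holds for the cone of $(R/\sigma)[\ph^{-1}]\to E/\sigma$. Since the differential lowers the excess by $3$, this gives (3).
\end{proof}

\section{The Free Surface Algebra on a Commuting Variable}\label{SEC:Free}

In this section we study a surface algebra $W$ made of surfaces with marked points which are allowed to collide. We show that $W$ maps to every surface algebra without $\sigma$-torsion, and we compute its homology after inverting one class.

Let $F$ be the derived left adjoint of the restriction from surface algebras to $\cD$-algebras. If $A$ is built from cells, then $F(A)$ is the surface algebra with the same cells. The moduli space underlying $\cS_g(n)$ is the homotopy quotient, by the diffeomorphism group, of the space of embeddings of $n$ disks in $\Sigma_{g,1}$. Hence
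\[
F(A)\simeq\bigoplus_g\Big(\int_{\Sigma_{g,1}}A\Big)_{h\Gamma_{g,1}},
\]
where the integral denotes factorization homology. For a commutative algebra, factorization homology is the tensor of the algebra with the surface \cite[Section 5]{AF}.

\begin{defn}
Let $W=F(\Q[y])$, where $y$ has bidegree $(1,0)$. Let $\pi:\cC_g\to B\Gamma_{g,1}$ be the universal surface and $\cC_g^N$ its $N$th fiber power. Then
\begin{equation}\label{EQN:W}
H(W)=\bigoplus_{g,N\ge0}H_*(\cC_g^N)_{S_N},
\end{equation}
and the displayed summand has genus $g+N$. Let $a$ and $b$ be simple closed curves on $\Sigma_{1,1}$ which cross once. We denote by $\eta\in H_{3,2}(W)$ the class of $a\times b$ in a fiber of $\cC_1^2$.
\end{defn}

\begin{lem}\label{LEM:map}
Let $E$ be a surface algebra such that $\sigma$ is injective on $H(E)$. Then there is a map of surface algebras $W\to E$ which sends $\eta$ to a non-zero multiple of $\ph$ modulo $\sigma H(E)$.
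\end{lem}
\begin{proof}
The $E_2$-indecomposables of $\Q[y]$ are computed by the double bar construction, and have one class in each bidegree $(m,2m-2)$, $m\ge1$. The $\cD$-indecomposables are their homotopy $SO(2)$-orbits, so they too lie in even degrees. A minimal cell structure for the $\cD$-algebra $\Q[y]$ thus has only even cells. (See \cite{GKR2} for these two facts about indecomposables, namely the bar construction and minimal cell structures.)

We define a map $\Q[y]\to E$ cell by cell, starting with $y\mapsto\sigma$. Suppose it is defined on a subcomplex $A$. The next cell is attached along a class of odd degree in $H(A)$, and the map $H(A)\to H(E)$ factors through $H(F(A))$. Filtering $F(A)$ by its cells and using \eqref{EQN:Sk}, we see that $H(F(A))[\sigma^{-1}]$ lies in even degrees. The attaching class is therefore killed in $H(E)$ by a power of $\sigma$, and so is zero. Thus the map extends. By adjunction we obtain $W\to E$.

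To find the image of $\eta$, frame $\Sigma_{1,1}$ as a subset of a flat torus. Remove from $a\times b$ a small disk around the point where the two marked points collide. What remains is a family of framed configurations. Its boundary is the loop $[y,y]$ in which one point circles the other and neither framing turns. The class $\eta$ is represented by this family together with a $2$-chain bounding $[y,y]$, inserted at the collision point.

In $E$ the marked points become handles, and the $2$-chain becomes a chain bounding $[\sigma,\sigma]$. Changing this chain by a cycle changes the image of $\eta$ by an element of $\sigma H(E)$. We may therefore replace it with a chain in $B\Gamma_{2,1}$, and we obtain a class $z\in H_2(\Gamma_{3,1})$.

Moving the two handles acts trivially on the first homology of the genus $3$ surface. Hence $\lambda(z)=\pm\mu([\sigma,\sigma])$. Up to inversion, $[\sigma,\sigma]$ is the mapping class $T_\partial T_1^{-1}T_2^{-1}$, where $T_\partial$ is the boundary twist of $\Sigma_{2,1}$ and $T_i$ is the twist around the $i$th handle. In $\Gamma_{2,0}$ we have $T_\partial=1$ and $T_1=T_2$. By \eqref{EQN:Meyer} we get $\lambda(z)=\pm\frac25$, so $z$ is a non-zero multiple of $\ph$.
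\end{proof}

We next compute $H(W)[\eta^{-1}]$. Let $\Lambda$ be the exterior algebra on the local system $V=H_1(\Sigma_{g,1})$, with $V$ regarded as odd. There is a unique class $\omega\in H^1(\cC_g,\partial\cC_g;V)$ which restricts to the identity of $V$ on each fiber. It is an even element of $H^*(\cC_g,\partial\cC_g;\Lambda)$. Using the intersection form, put $e=\pm\,\omega\cdot\omega\in H^2(\cC_g,\partial\cC_g)$, with the sign chosen so that $\pi_!e=-2g$. By Morita's formula \cite{Mor}, the class $e$ lifts the vertical Euler class. For $i+j\geq2$ let
\[
m_{ij}=\pi_!(e^i\omega^j)\in H^{2i+j-2}(\Gamma_{g,1};\Lambda^j).
\]
In particular $m_{j+1,0}=(-1)^{j+1}\kappa_j$. Kawazumi's theorem \cite{Ka1,Ka2}, combined with \cite{MW}, says that
\begin{equation}\label{EQN:Kawazumi}
\Q[m_{ij}:i+j\ge2]\longrightarrow H^*(\Gamma_{g,1};\Lambda^*)
\end{equation}
is an isomorphism in any fixed cohomological and exterior degree once $g$ is large; see also \cite{ER}. Let $\int:\Lambda\to\Q$ be the projection to the top exterior power, normalized by $\int m_{02}^g/g!=1$.

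\begin{defn}
Let $P=\Q[y,\ell^{\pm1},c_{ij}:i+j\ge2]$, and abbreviate $h=c_{02}$ and $J=c_{03}$. The bidegrees of $y$, $\ell$ and $c_{ij}$ are $(1,0)$, $(3,2)$ and $(-j,2i-2)$. We collect the variables in the series
\[
I(x,u)=-\tfrac u2\log\ell+\sum_{i+j\ge2}c_{ij}u^ix^j,
\]
so that $\exp\pi_!I(\omega,e)=\ell^g\exp\sum c_{ij}m_{ij}$. Define $\chi:H(W)\to P$ by evaluating a class in $H_*(\cC_g^N)$ on
\begin{equation}\label{EQN:Theta}
\int\exp\big(\pi_!I(\omega,e)\big)\prod_{a=1}^N(y+\omega_a),
\end{equation}
where $\omega_a$ is pulled back from the $a$th factor.
\end{defn}

\begin{prop}\label{PROP:chi}
The map $\chi$ induces an isomorphism of bigraded rings $H(W)[\eta^{-1}]\cong P$, and $\chi(\sigma)=\ell h$.
\end{prop}
\begin{proof}
The product in $W$ is the boundary connected sum. On such a sum, $\omega$ is the sum of the classes of the two pieces, extended by zero. Hence the $m_{ij}$ are additive, and $\chi$ is a ring map. The definition gives $\chi(\sigma)=\ell h$ and $\chi(\eta)=\pm\ell/2$.

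By the Leray--Hirsch theorem, cap product with $\prod_a(y+\omega_a)$ gives an isomorphism
\[
\bigoplus_NH_*(\cC_g^N)_{S_N}\cong\Q[y]\otimes H_*(\Gamma_{g,1};\Lambda).
\]
The map $\int$ makes $H_r(\Gamma_{g,1};\Lambda^{2g-j})$ dual to $H^r(\Gamma_{g,1};\Lambda^j)$. On this summand $\chi$ is $\ell^g$ times the dual of \eqref{EQN:Kawazumi}. Multiplication by $\eta$ raises $g$ by one and preserves $r$ and $j$. In the colimit we therefore get an isomorphism.
\end{proof}

Since $\ell h$ is not a zero divisor, it follows that $H(W/\sigma)[\eta^{-1}]=P/(h)$. The unit $R\to W$ thus gives maps
\begin{equation}\label{EQN:units}
H(R)\to P,\qquad H(R/\sigma)\to P/(h).
\end{equation}
For $f\in\Q[x,u]$ with $f(0,0)=0$, let $L_f$ be the derivation of $P$ determined by $L_fy=0$ and
\begin{equation}\label{EQN:L}
L_fI=-(f\,\partial_xI+u\,\partial_xf),\qquad\text{that is,}\qquad L_fe^{I/u}=-\partial_x\big(fe^{I/u}\big).
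\end{equation}

\begin{prop}\label{PROP:invariance}
The images of both maps in \eqref{EQN:units} are killed by $\partial_y$ and by all $L_f$.
\end{prop}
\begin{proof}
Fix $i,k\ge0$, and regard $u$ as the generator of $H^*(BSO(2))$. The rule $y\mapsto y+\epsilon u^iy^k$ defines a map $\Q[y]\to\Q[y,\epsilon]/(\epsilon^2)$ of commutative algebras with trivial $SO(2)$-action, where $\epsilon$ has a suitable bidegree. This is a map of $\cD$-algebras, so it induces a map of surface algebras $W\to W\otimes\Q[\epsilon]/(\epsilon^2)$. On homology the induced map is $1+\epsilon D$ for a derivation $D$, which extends to $P$. A map of surface algebras commutes with the unit from $R$, and so does the induced map on cones of $\sigma$. Hence $D$ kills both images in \eqref{EQN:units}. It remains to compute $D$.

In terms of \eqref{EQN:W}, the map $D$ is the sum over $a$ of the maps which cap with $e_a^i$ and then repeat the $a$th point $k$ times. In \eqref{EQN:Theta} this replaces one factor $y+\omega_a$ with $e_a^i(y+\omega_a)^k$. Write
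\[
u^i(y+x)^k=v+f(x,u),\qquad v\in\Q[y],\quad f(0,0)=0 .
\]
The class $f(\omega,e)$ vanishes on the boundary. By Leray--Hirsch it equals $\xi(\omega)$ in absolute cohomology, for a unique $\xi\in H^*(\Gamma_{g,1};\mathrm{Hom}(V,\Lambda))[y]$. We regard $\xi$ as an even class with values in the derivations of $\Lambda$. Thus $D$ acts on \eqref{EQN:Theta} by applying $v\partial_y+\xi$ to the product $\prod_a(y+\omega_a)$.

We now integrate by parts, using $\int\xi(\alpha)=-\int\mathrm{div}(\xi)\alpha$. On the exponent, $\xi$ gives
\[
\xi\big(\pi_!I(\omega,e)\big)=\pi_!\big((f\,\partial_xI)(\omega,e)\big).
\]
To find the divergence, note that $\pi_!(\omega\otimes\omega)$ is, up to sign, the inverse of the intersection form. Hence $\xi=\pm\pi_!(\omega\otimes f(\omega,e))$, where we identify $V$ with its dual. So $\mathrm{div}(\xi)$ is, up to sign, the fiber integral of the contraction of $f(\omega,e)$ with $\omega$. This contraction is a derivation which kills $e$ and sends $\omega$ to $\pm e$. Therefore
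\[
\mathrm{div}(\xi)=\pm\,\pi_!\big(e\,(\partial_xf)(\omega,e)\big),
\]
with a sign independent of $f$. For $f=x$ the derivation $\xi$ multiplies by the exterior degree, so $\mathrm{div}(\xi)=-2g=\pi_!e$. The sign is thus positive.

Altogether $D=v\partial_y+L_f$, where $L_f$ is extended $\Q[y]$-linearly in $f$. By induction on $k$, the derivations $\partial_y$ and $L_{u^ix^k}$ are $\Q[y]$-linear combinations of these.
\end{proof}

\section{The Secondary Stable Homology}\label{SEC:Secondary}

In this section we bound $H(R/\sigma)[\ph^{-1}]$ from above and from below, and find that the bounds agree. We call an element \emph{invariant} if it is killed by $\partial_y$ and by all $L_f$. Let $q(m)$ be the number of partitions of $m$ with no part congruent to $2$ modulo $3$. We put $q(m)=0$ unless $m$ is a non-negative integer.

We first describe $\chi$ on the stable homology $K=H(R)[\sigma^{-1}]$. Let $\langle-\rangle$ be the Gaussian expectation in $x$, given by $\langle x^{2m}\rangle=(2m-1)!!\,(-u/2h)^m$ and $\langle x^{2m+1}\rangle=0$. Let $I_+=I+\frac u2\log\ell-hx^2$, and define $s_j,l_j\in P[h^{-1}]$ by
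\[
G=\big\langle e^{I_+/u}\big\rangle=1+\sum_{j\ge1}s_ju^j=\exp\sum_{j\ge1}l_ju^j .
\]

\begin{lem}\label{LEM:Gaussian}
For $z\in H_{2k}(\Gamma_{g,1})$, the element $\chi(z)$ is $(-1)^k(\ell h)^g$ times the value of $\exp(-\sum_{j\geq1} l_j\kappa_j)$ on $z$. Consequently $\chi$ identifies $K$ with the polynomial ring $\Q[\sigma^{\pm1},s_1,s_2,\dots]$.
\end{lem}
\begin{proof}
The formal integral of $e^{I/u}$ over $x$ is a constant times $\sqrt u\,(\ell h)^{-1/2}G$. It is invariant by \eqref{EQN:L}. Since $\ell h=\chi(\sigma)$ is invariant, so are the $l_j$.

Let $\mathfrak a\subset P[h^{-1}]$ be the ideal generated by $y$ and by the $c_{ij}$ with $j\ge1$ other than $h$. Modulo $\mathfrak a$ we have $l_j=c_{j+1,0}$, and the formula follows from \eqref{EQN:Theta}. Both sides are invariant, so it suffices to show that $\mathfrak a$ contains no non-zero invariant. For $(i,m)\ne(0,0),(0,1)$ we have
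\[
-L_{u^ix^m}\equiv2h\,\frac{\partial}{\partial c_{i,m+1}}+m\,\frac{\partial}{\partial c_{i+1,m-1}}\pmod{\mathfrak a}.
\]
Take an invariant in $\mathfrak a$, and consider its part of lowest degree in the generators of $\mathfrak a$. By induction on $m$, this part is killed by the derivatives in all of these generators. So it is zero.

The last statement follows from Theorem \ref{THM:known}\eqref{K:MW}.
\end{proof}

We rescale $\ph$ so that $\chi(\ph)=\sigma^3s_1$. Then $\chi(\ph)\equiv-\frac{15}{16}\ell^3J^2$ modulo $h$. Inverting $\ph$ in $P/(h)$ thus gives the ring $\bar P=P[J^{-1}]/(h)$.

\begin{lem}\label{LEM:upper}
The invariants of $\bar P$ have a multiplicative filtration whose associated graded ring embeds in $\Q[\ph^{\pm1},b_1,b_3,b_4,\dots]$, where $b_w$ has bidegree $(2w,2w)$. In particular, in a bidegree of excess $\delta$ they have dimension at most $q(\delta/2)$.
\end{lem}
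\begin{proof}
An invariant is a polynomial over $\Q[\ell^{\pm1},J^{\pm1}]$ in the $c_{ij}$ other than $h$ and $J$. These variables have positive excess $6i+2j-6$. We filter by the lowest degree in these variables. By \eqref{EQN:L}, the lowest degree part of an invariant is killed by
\[
3J\,\frac{\partial}{\partial c_{i,m+2}}+m\,\frac{\partial}{\partial c_{i+1,m-1}},\qquad (i,m)\ne(0,0),(0,1).
\]
There is one such operator for each variable $c_{ij}$ with $j\ge2$, and the system is triangular. Its joint kernel is thus a polynomial ring on homogeneous linear forms, one for each $c_{i0}$ with $i\ge2$ and one for each $c_{i1}$ with $i\ge1$. Their excesses $6i-6$ and $6i-4$ are the numbers $2w$ with $w>0$ and $w\not\equiv2\pmod3$.

The remaining derivation $L_x$ is the grading in which $\ell$ has weight $2$ and $c_{ij}$ has weight $-j$. The unit $\ell^2J$ has weight $1$ and excess $0$, so we can rescale the linear forms to have weight $0$. The weight $0$ part of $\Q[\ell^{\pm1},J^{\pm1}]$ is $\Q[\ph^{\pm1}]$. Multiplying the linear forms by powers of $\ph$ gives the $b_w$.
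\end{proof}

For the lower bound, write $\sA=\sum A_jt^j$, and put
\[
\sC=\frac{\sA+\sB}{12}=\sum_{j\ge1}\frac{j}{6j-1}A_jt^j,\qquad \Phi=X\sA+Y\sC=1+\sum_{j\ge1}\Phi_jt^j .
\]
Note that $\Phi_1$ is a unit in the power series ring $\Q[[p]]$.

\begin{defn}
Fix a bidegree $(g,2k)$ and let $n=3k-g$. An element of $K[\ph^{-1}]$ of this bidegree has the form $\sigma^gf$, where $f\in\Q[s_1^{\pm1},s_2,\dots]$ has degree $k$ if $s_j$ is given degree $j$. We define
\[
\rho(\sigma^gf)=f(\Phi_1,\Phi_2,\dots)\ \in\ \Q[[p]]/(\text{weight}\ge n).
\]
The target of $\rho$ has dimension $\sum_{i<n}q(i)$.
\end{defn}

\begin{lem}\label{LEM:lower}\quad
\begin{enumerate}
\item\label{L:vanish} The map $\rho$ vanishes on the image of $H(R)[\ph^{-1}]$.
\item\label{L:onto} The restriction of $\rho$ to $K_{g,2k}$ is surjective if $5k\le2g+2$. Hence $\rho$ is surjective on $K[\ph^{-1}]_{g,2k}$ for all $g$ and $k$.
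\end{enumerate}
\end{lem}
\begin{proof}
For \eqref{L:vanish}, it is enough to treat a class $z\in H_{2k}(\Gamma_{g,1})$. We specialize the $c_{ij}$ by setting
\[
I_+=x^3+u\log\Big(1+\sum_{m\ge1}\alpha_mu^m+x\sum_{m\ge0}\beta_mu^m\Big).
\]
With $t=-u/(64h^3)$, direct expansion gives $\langle e^{x^3/u}\rangle=\sA$ and $\langle xe^{x^3/u}\rangle=-4h\,\sC$. Thus $G$ becomes $\Phi$, where
\[
p_{3m}=(-64h^3)^m\alpha_m,\qquad p_{3m+1}=-4h(-64h^3)^m\beta_m .
\]
So $p_w$ is $h^w$ times an independent variable, and $\chi(z)=\sigma^gf$ becomes a non-zero multiple of $\ell^gh^{-n}f(\Phi_1,\Phi_2,\dots)$. But $\chi(z)$ lies in $P$, so it has no pole at $h=0$. Hence $f(\Phi_1,\Phi_2,\dots)$ has no terms of weight less than $n$.

For \eqref{L:onto}, let $z_j$ be $\Phi_j/\Phi_1^j$ minus its constant term, for $j\ge2$. Let $U_m$ be the span of the products $z_{j_1}\cdots z_{j_r}$ with $j_1+\dots+j_r\le m$. The image of $K_{g,2k}$ is that of $\Phi_1^kU_k$, and the hypothesis says that $k\ge2(n-1)$. It therefore suffices to prove the following claim: each monomial of weight $w$ agrees, modulo higher weight, with an element of $U_{2w}$.

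Let $w_1<w_2<\cdots$ be the numbers $1,3,4,6,\dots$, and put
\[
F_r(j)=\frac1{jA_j}\,\frac{\partial\Phi_j}{\partial p_{w_r}},\qquad j\geq 1.
\]
The linear part of $z_j$ is a non-zero multiple of $\sum_r(F_r(j)-F_r(1))\,p_{w_r}$. Let $D_r(j)$ be the product of the first $r$ of the factors $6j-1,\ 6j-5,\ 6j-7,\ 6j-11,\dots$. Since $A_j/A_{j-1}=12(6j-1)(6j-5)/j$, we find
\[
F_{2m}(j)=\frac{(j-1)\cdots(j-m+1)}{12^m\,D_{2m}(j)},\qquad
F_{2m+1}(j)=\frac{(j-1)\cdots(j-m)}{12^m\,D_{2m+1}(j)} .
\]
Each $F_r$ has a pole which the earlier ones lack. So $1,F_1,\dots,F_r$ is a basis for the rational functions with denominator $D_r$ and numerator of degree at most $r$. Such a function is determined by its values at $j=1,\dots,r+1$. It follows that some linear combination $\zeta_r$ of $z_2,\dots,z_{r+1}$ has linear part $p_{w_r}$ plus variables of higher weight. Since $r+1\le2w_r$, we have $\zeta_r\in U_{2w_r}$.

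We prove the claim by induction on $w$. For a product of at least two variables, we multiply the elements already found for the factors. The result has no linear part. For $p_{w_r}$, we subtract such products from $\zeta_r$, in order of increasing weight, to remove its non-linear terms of weight at most $w_r$. This proves the claim.

The last statement follows because multiplication by a high power of $\ph$ moves any bidegree into the range $5k\le2g+2$.
\end{proof}

We can now compare the two bounds.

\begin{thm}\label{THM:secondary}
The map $\sigma$ is injective on $H(R)[\ph^{-1}]$, and
\[
H(R/\sigma)[\ph^{-1}]\cong\Q[\ph^{\pm1},b_1,b_3,b_4,b_6,b_7,\dots],
\]
with one generator $b_w$ of genus $2w$ and degree $2w$ for each positive $w\not\equiv2\pmod3$. Moreover, $H(R)[\ph^{-1}]$ is the kernel of $\rho$ in $K[\ph^{-1}]$.
\end{thm}
\begin{proof}
Put $M=H(R)[\ph^{-1}]$ and $Q=H(R/\sigma)[\ph^{-1}]$, and let $T$ be the image of $M$ in $K[\ph^{-1}]$. For a bigraded $\Q[\ph^{\pm1}]$-module, the dimension in a bidegree depends only on the excess $\delta$. We denote it by $r_\delta$. By \eqref{EQN:les},
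\begin{equation}\label{EQN:chain}
r_\delta(T/\sigma T)\le r_\delta(M/\sigma M)\le r_\delta(Q),
\end{equation}
and these numbers vanish for $\delta<0$. Filtering $K[\ph^{-1}]$ by the submodules $\sigma^{-a}T$ and using Lemma \ref{LEM:lower}, we get for all $m$
\begin{equation}\label{EQN:count}
\sum_{i<m}r_{2i}(T/\sigma T)=r_{2m}\big(K[\ph^{-1}]/T\big)\ge\sum_{i<m}q(i).
\end{equation}

We show by induction on $n$ that $M\to Q$ is surjective in excess less than $n$. For $n=0$ there is nothing to prove. Assume the statement for $n$, and let $E$ be the surface algebra from Lemma \ref{LEM:truncation}.

We claim that $\sigma$ is injective on $H(E)$. By the inductive hypothesis, $H(E)\to H(E/\sigma)$ is surjective in excess less than $n$. So by \eqref{EQN:les}, the map $\sigma$ is injective on $H(E)_\delta$ for $\delta\le n-2$. For $\delta\ge n-1$, Lemma \ref{LEM:Massey} shows that its kernel lies in $\sigma H(E)_{\delta+2}$, which is zero. This proves the claim.

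Lemma \ref{LEM:map} now gives a map $W\to E$ under which $\eta$ acts invertibly on $H(E/\sigma)=H(E)/\sigma$. The unit $R\to E$ factors through $W$, so we obtain a factorization
\[
Q\longrightarrow H(W/\sigma)[\eta^{-1},\ph^{-1}]=\bar P\longrightarrow H(E/\sigma).
\]
The composite is injective in excess at most $n$. The first map lands in the invariants, by Proposition \ref{PROP:invariance}. Thus Lemma \ref{LEM:upper} gives $r_\delta(Q)\le q(\delta/2)$ for $\delta\le n$. Comparing with \eqref{EQN:count}, we see that all three terms of \eqref{EQN:chain} equal $q(\delta/2)$ for $\delta\le n$. In particular $M\to Q$ is surjective in excess $n$, which completes the induction.

By \eqref{EQN:les}, the map $\sigma$ is injective on $M$, so $M=T$ and $Q=T/\sigma T$. The ring $Q$ embeds in the invariants of $\bar P$ and attains the bound of Lemma \ref{LEM:upper}. Its associated graded ring is thus the full polynomial ring, and lifting the generators gives the stated isomorphism. Finally, equality holds in \eqref{EQN:count}, so $T$ is the kernel of $\rho$.
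\end{proof}

\begin{cor}
If $5d\le4g-4$, then $H_d(\Gamma_{g,1},\Gamma_{g-1,1};\Q)$ has dimension $q(\frac32d-g)$.
\end{cor}
\begin{proof}
By Theorem \ref{THM:known}\eqref{K:GKR}, this group does not change when $\ph$ is inverted.
\end{proof}

\section{Betti Numbers of the Moduli Space}\label{SEC:Betti}

In this section we remove the localization at $\ph$, and then pass to closed surfaces.

\begin{thm}\label{THM:boundary}
Let $5d\le4g-5$. Then $H^d(\Gamma_{g,1};\Q)$ is spanned by monomials in the $\kappa_j$. If $d=2k$, the polynomials $\FZ_{k,\tau}$ with $|\tau|<3k-g$ are a basis for the relations. This holds whichever value is given to $\kappa_0$.
\end{thm}
\begin{proof}
Let $\sigma$ act on $R$ from the left and $\ph$ from the right. Let $R'$ be the homotopy pullback of $R[\sigma^{-1}]$ and $R[\ph^{-1}]$ over $R[\sigma^{-1},\ph^{-1}]$. The fiber of $R\to R'$ has an exhaustive filtration whose quotients are the double desuspensions of $\sigma^{-a}\ph^{-b}\cdot R/(\sigma,\ph)$ with $a,b\ge1$. By Theorem \ref{THM:known}\eqref{K:GKR}, the homology of such a quotient lies in bidegrees with
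\[
5d-4g\ge4a+2b-10\ge-4 .
\]
So $H(R)=H(R')$ in the range of the theorem.

By Theorem \ref{THM:secondary} and the Mayer--Vietoris sequence, the groups $H_{g,2k}(R')$ and $H_{g,2k-1}(R')$ are the kernel and cokernel of the restriction of $\rho$ to $K_{g,2k}$. In our range the cokernel is zero, by Lemma \ref{LEM:lower}\eqref{L:onto}. Dually, the $\kappa$-monomials span the cohomology, and the components of $\rho$ are a basis for the relations. By Lemma \ref{LEM:Gaussian} these components are, up to sign, the polynomials defined like $\FZ_{k,\tau}$ with $\Phi$ in place of $\Psi$.

It remains to compare $\Phi$ and $\Psi$. We have
\[
\Psi=(1-p_1)(X'\sA+Y'\sC),\qquad X'=\frac{X-Y}{1-p_1},\quad Y'=\frac{12\,Y}{1-p_1}.
\]
The substitution $(X,Y)\mapsto(X',Y')$ is an automorphism of $\Q[[p]]$ which preserves the filtration by weight. The factor $1-p_1$ multiplies $e^{-\gamma}$ by the unit $(1-p_1)^{-\kappa_0}$. Neither changes the span of the coefficients of weight less than $3k-g$.
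\end{proof}

\begin{thm}\label{THM:Mg}
Let $5d\le 4g-5$. Then $H^d(\M_g;\Q)$ is spanned by monomials in the classes $\kappa_j$. In particular it is zero if $d$ is odd. If $d=2k$, the polynomials $\FZ_{k,\tau}$ with $3k-g-1-|\tau|$ even and non-negative are a basis for the relations among these monomials.
\end{thm}
\begin{proof}
Let $\pi:\M_{g,1}\to\M_g$ be the universal curve, with cotangent class $\psi$. On $\M_{g,1}$ we use the classes $\kappa_j$ pulled back from $\M_g$. Rationally, $B\Gamma_{g,1}$ is a circle bundle over $\M_{g,1}$ with Euler class $-\psi$. Theorem \ref{THM:boundary} and the Gysin sequence show that, in our range, $H^d(\M_{g,1})$ is spanned by monomials in $\psi$ and the $\kappa_j$, and that $\psi:H^{d-2}(\M_{g,1})\to H^d(\M_{g,1})$ is injective. The first statement follows from the formula
\begin{equation}\label{EQN:transfer}
\pi_*(\psi\cdot\pi^*\alpha)=(2g-2)\alpha .
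\end{equation}

The listed polynomials are relations by \cite{PP}, and they are linearly independent by Theorem \ref{THM:boundary}. To see that there are no others, we use the extended relations of \cite{PPZ}, restricted to $\M_{g,1}$. Put $\mathsf H_0=\sA$ and $\mathsf H_1=\sB$. These relations say that the coefficient $Z^a_{k,\tau}$ of $t^kp^\tau$ in
\[
e^{-\gamma}\,\frac{\mathsf H_a(t\psi)}{\Psi(t\psi)}
\]
vanishes when $3k-g-1-|\tau|-a$ is even and non-negative.

For each $\tau$ with $|\tau|<3k-g$, exactly one $a\in\{0,1\}$ satisfies this condition. Setting $\psi=0$ in these $Z^a_{k,\tau}$ gives, up to sign, the relations of Theorem \ref{THM:boundary} with $\kappa_0=2g-1$. So any relation of degree $k$ on $\M_{g,1}$ is a linear combination of the $Z^a_{k,\tau}$ plus $\psi$ times a polynomial. That polynomial is again a relation, because $\psi$ is injective. By induction, all relations of degree $k$ are linear combinations of the relations $\psi^mZ^a_{k-m,\tau}$.

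We now apply \eqref{EQN:transfer} on the level of polynomials, with $\pi_*\psi^{j+1}=\kappa_j$. If $(m,a)\ne(0,0)$, then $t^m\mathsf H_a/\Psi=\partial\log\Psi/\partial p_{3m+a}$. Hence $\pi_*(\psi^{m+1}Z^a_{k-m,\tau})$ is the coefficient of $t^kp^\tau$ in $-\partial e^{-\gamma}/\partial p_{3m+a}$. This is a multiple of $\FZ_{k,\tau\cup\{3m+a\}}$, which is on our list. If $m=a=0$, then $\sA/\Psi=1-\sum_wp_w\,\partial\log\Psi/\partial p_w$, and we get a multiple of $\FZ_{k,\tau}$, which is also on the list. Thus the list spans all relations on $\M_g$.
\end{proof}

\begin{cor}
Let $10k\le4g-5$. Then the tautological Chow group $R^k(\M_g)$ maps isomorphically to $H^{2k}(\M_g;\Q)$. The dimension of this group is
\[
p(k)-\sum_{i\ge0}q(3k-g-1-2i),
\]
where $p(k)$ is the number of partitions of $k$.
\end{cor}
\begin{proof}
The Faber--Zagier relations hold in the Chow ring \cite{PP}, and the sum counts them.
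\end{proof}

For example, $H^{21}(\M_{30};\Q)$ and $H^{23}(\M_{30};\Q)$ are zero, and $H^{22}(\M_{30};\Q)$ has dimension $56-2=54$.

We return to algebraic string operations. A finite dimensional $A_\infty$ algebra with a non-degenerate invariant inner product is a $V_\infty$ algebra, with the inverse form as its co-inner product. Its state sum on fatgraphs defines a cohomology class on $\M_{g,1}$ \cite{Ko}, and hence on $\Gamma_{g,1}$. In our range these algebras see every homology class.

\begin{cor}
Let $5d\le4g-5$. Every non-zero class in $H_d(\Gamma_{g,1};\Q)$ pairs non-trivially with the state sum of some one-dimensional $\Z/2$-graded $V_\infty$ algebra.
\end{cor}
\begin{proof}
By Igusa \cite{I} and Mondello \cite{Mon}, the state sums of the one-dimensional $A_\infty$ algebras with inner product span all polynomials in the $\kappa_j$. Now apply Theorem \ref{THM:boundary}.
\end{proof}

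\begin{rem}
Theorem \ref{THM:secondary} holds in every excess. The slope $\frac45$ enters only through Theorem \ref{THM:known}\eqref{K:GKR} and the bound in Lemma \ref{LEM:lower}\eqref{L:onto}. We do not know the largest slope for which Theorem \ref{THM:Mg} holds. We have also not treated surfaces with several boundary circles. For these one would need to compute $H(\cS(k))[\ph_0^{-1}]$ for all $k$.
\end{rem}

\begin{thebibliography}{GKR2}
\bibitem[AF]{AF} D.~Ayala and J.~Francis, \emph{Factorization homology of topological manifolds}, J. Topol. 8 (2015).
\bibitem[B]{B} S.~Boldsen, \emph{Improved homological stability for the mapping class group with integral or twisted coefficients}, Math. Z. 270 (2012).
\bibitem[DPR]{DPR} G.~Drummond-Cole, K.~Poirier and N.~Rounds, \emph{Chain-level string topology operations}, arXiv:1506.02596.
\bibitem[ER]{ER} J.~Ebert and O.~Randal-Williams, \emph{Stable cohomology of the universal Picard varieties and the extended mapping class group}, Doc. Math. 17 (2012).
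\bibitem[F]{F} C.~Faber, \emph{A conjectural description of the tautological ring of the moduli space of curves}, in Moduli of Curves and Abelian Varieties, Vieweg, 1999.
\bibitem[GKR1]{GKR1} S.~Galatius, A.~Kupers and O.~Randal-Williams, \emph{$E_2$-cells and mapping class groups}, Publ. Math. IH\'ES 130 (2019).
\bibitem[GKR2]{GKR2} S.~Galatius, A.~Kupers and O.~Randal-Williams, \emph{Cellular $E_k$-algebras}, arXiv:1805.07184.
\bibitem[H]{H} J.~Harer, \emph{Stability of the homology of the mapping class groups of orientable surfaces}, Ann. of Math. 121 (1985).
\bibitem[I]{I} K.~Igusa, \emph{Graph cohomology and Kontsevich cycles}, Topology 43 (2004).
\bibitem[J]{J} F.~Janda, \emph{Frobenius manifolds near the discriminant and relations in the tautological ring}, Lett. Math. Phys. 108 (2018).
\bibitem[Ka1]{Ka1} N.~Kawazumi, \emph{A generalization of the Morita--Mumford classes to extended mapping class groups for surfaces}, Invent. Math. 131 (1998).
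\bibitem[Ka2]{Ka2} N.~Kawazumi, \emph{On the stable cohomology algebra of extended mapping class groups for surfaces}, Adv. Stud. Pure Math. 52 (2008).
\bibitem[KM]{KM} N.~Kawazumi and S.~Morita, \emph{The primary approximation to the cohomology of the moduli space of curves and cocycles for the stable characteristic classes}, Math. Res. Lett. 3 (1996).
\bibitem[Ko]{Ko} M.~Kontsevich, \emph{Feynman diagrams and low-dimensional topology}, First European Congress of Mathematics II, Birkh\"auser, 1994.
\bibitem[KTV]{KTV} M.~Kontsevich, A.~Takeda and Y.~Vlassopoulos, \emph{Pre-Calabi--Yau algebras and topological quantum field theories}, arXiv:2112.14667.
\bibitem[MW]{MW} I.~Madsen and M.~Weiss, \emph{The stable moduli space of Riemann surfaces: Mumford's conjecture}, Ann. of Math. 165 (2007).
\bibitem[Mon]{Mon} G.~Mondello, \emph{Combinatorial classes on $\overline{\M}_{g,n}$ are tautological}, Int. Math. Res. Not. (2004).
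\bibitem[Mor]{Mor} S.~Morita, \emph{Families of Jacobian manifolds and characteristic classes of surface bundles I, II}, Ann. Inst. Fourier 39 (1989) and Math. Proc. Cambridge Philos. Soc. 105 (1989).
\bibitem[Mu]{Mu} D.~Mumford, \emph{Towards an enumerative geometry of the moduli space of curves}, in Arithmetic and Geometry II, Birkh\"auser, 1983.
\bibitem[PP]{PP} R.~Pandharipande and A.~Pixton, \emph{Relations in the tautological ring of the moduli space of curves}, Pure Appl. Math. Q. 17 (2021).
\bibitem[PPZ]{PPZ} R.~Pandharipande, A.~Pixton and D.~Zvonkine, \emph{Relations on $\overline{\M}_{g,n}$ via $3$-spin structures}, J. Amer. Math. Soc. 28 (2015).
\bibitem[PT]{PT} K.~Poirier and T.~Tradler, \emph{The combinatorics of directed planar trees}, arXiv:1704.05557.
\bibitem[R1]{R1} O.~Randal-Williams, \emph{Homological stability for unordered configuration spaces}, Q. J. Math. 64 (2013).
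\bibitem[R2]{R2} O.~Randal-Williams, \emph{Resolutions of moduli spaces and homological stability}, J. Eur. Math. Soc. 18 (2016).
\bibitem[Ta]{Ta} H.~Tamanoi, \emph{Stable string operations are trivial}, Int. Math. Res. Not. (2009).
\bibitem[Ti]{Ti} U.~Tillmann, \emph{Higher genus surface operad detects infinite loop spaces}, Math. Ann. 317 (2000).
\bibitem[TZ]{TZ} T.~Tradler and M.~Zeinalian, \emph{Algebraic string operations}, K-Theory 38 (2007).
\bibitem[V]{V} C.~Vafa, \emph{Topological Landau--Ginzburg models}, Modern Phys. Lett. A 6 (1991).
\end{thebibliography}

\end{document}
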